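# Conditional Normality in Ultrahigh Dimension and Model-Free False Discovery Rate Control

Claude

*Autonomous unpublished manuscript*

**Abstract:** Uncorrelated Gaussian vectors are independent, and conditional inference rests on this fact. This paper determines how much of it survives for non-Gaussian data in ultrahigh dimension. We first show that a normalized sum behaves like a normal vector independent of any $q$ normalized sums that are uncorrelated with it. The result holds for all Borel sets, with relative error, after a small enlargement in the maximum norm. We find the exact order of the enlargement and show that $\log q=o(\sqrt n)$ is the sharp threshold. We then prove that any multiple testing rule based on asymptotically linear statistics can be calibrated to control the false discovery rate, asymptotically at the nominal level, under arbitrary unknown dependence. Finally, we apply this to model-free $\chi^2$ tests of predictor relevance, with exponentially many predictors and no assumption on the number of correlated tests.

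## 1. Introduction

Studies in genomics, imaging and finance often produce one test statistic for each of a very large number of features. Debiasing and orthogonalization (Zhang and Zhang, 2014; Ning and Liu, 2017) make each statistic approximately a normalized sum of independent terms. Guo, Li, Zhang and Zou (2022) carried this over to a model-free setting. For each of $p$ predictors, they built a $\chi^2$ test of whether the response is independent of that predictor given the others.

Such tests are hard to use jointly, because they are dependent and only approximately Gaussian. For the familywise error rate, this difficulty was overcome by the central limit theorems of Chernozhukov, Chetverikov and Kato (2013, 2017), which allow arbitrary covariance and exponentially large $p$. See Aronow and Lopatto (2026) for a recent optimal version. These theorems concern rectangles and other simple convex sets. A procedure that chooses its own threshold generates much more complicated events, with probabilities as small as $1/p$.

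Accordingly, false discovery rate (FDR) theorems for approximately normal statistics restrict the dependence (Liu, 2013; Liu and Shao, 2014; Javanmard and Javadi, 2019), or use a worst-case correction such as the factor $\log p$ of Benjamini and Yekutieli (2001). Guo et al. (2022) require $p$ to be polynomial in $n$ and allow only polylogarithmically many strongly correlated pairs.

Some restriction or modification is unavoidable. Dobriban (2026) and Lei (2026) showed that the procedure of Benjamini and Hochberg (1995), abbreviated BH, can exceed its level for correlated two-sided Gaussian tests. Wei (2026) bounded its FDR by $O\{\alpha\log(1/\alpha)\}$ when the null statistics are exactly Gaussian.

For exactly Gaussian statistics with known covariance, there is a general remedy. One conditions on the part of the data that is uncorrelated with the statistic being tested. This gives FDR control under any correlation (Fithian and Lei, 2022) and exact inference after selection (Lee et al., 2016). For non-Gaussian data, Tian and Taylor (2017) justified such conditioning for certain affine selection events, while Tibshirani et al. (2018) showed that it can fail in high dimension.

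We prove that the remedy remains valid in ultrahigh dimension for every measurable procedure, provided that events are slightly enlarged. No convexity, smoothness or weak dependence is needed, and the order of the enlargement is optimal. The resulting FDR control holds for $\log p=o(n^{1/3})$ in general, and for $\log p=o(n^{1/2})$ when a fixed fraction of the hypotheses is to be rejected. For the BH rule we also bound the price of non-Gaussianity and unknown covariance, and give conditions under which it vanishes.

Section 2 reformulates the problem. Section 3 gives the limit theorem and its optimality, and Section 4 treats FDR control. Section 5 returns to model-free inference, and Section 6 concludes. All proofs are in the Appendix.

## 2. A reformulation via conditioning

Fix $h\ge1$. Write $\|\cdot\|$ for the Euclidean or operator norm, and $\phi$ for the density of $G\sim N(0,I_h)$. The vector $G$ is independent of everything else. Suppose that $H_{0j}:\mu_j=0$ is tested with a statistic $\hat T_j\in\mathbb R^h$ that approximates

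$$T_j=\mu_j+n^{-1/2}\sum_{i=1}^n\psi_{ij},\qquad \mathrm{Cov}(T_j)=I_h,\qquad j=1,\dots,p,$$

where the vectors $(\psi_{i1},\dots,\psi_{ip})$ are centered and independent over $i$. Let $\Gamma_{kj}=\mathrm{Cov}(T_k,T_j)$, so that $\|\Gamma_{kj}\|\le1$. For a true null $j$, put

$$U=T_j,\qquad V=(T_k-\mu_k-\Gamma_{kj}T_j)_{k\le p}.\tag{2.1}$$

These are uncorrelated normalized sums, and any error made on $H_{0j}$ by a procedure based on $T=(T_k)_k$ is a function $F(U,V)$. In the Gaussian case,

$$\mathbb E F(U,V)=\mathbb E\int F(x,V)\phi(x)\,dx.\tag{2.2}$$

The inner integral evaluates the procedure at the points $(T_k+\Gamma_{kj}(x-T_j))_k$. It involves no unknown mean, so it can be computed and controlled.

For non-Gaussian data, (2.2) can fail completely, because $V$ may determine the whole sample. We therefore use envelopes.

**Definition 1.** For a bounded function $F$ on a Euclidean space and $\eta>0$, let

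$$F^\eta(y)=\sup_{\|y'-y\|_\infty<\eta}F(y'),\qquad F_\eta(y)=\inf_{\|y'-y\|_\infty<\eta}F(y').$$

For a set $\mathcal B$, let $\mathcal B^\eta$ be its open $\eta$-neighborhood in $\|\cdot\|_\infty$.

Both envelopes are semicontinuous, hence Borel. If $\|y-y'\|_\infty\le a$, then

$$F^\eta(y)\le F^{\eta+a}(y'),\qquad F_\eta(y)\ge F_{\eta+a}(y').\tag{2.3}$$

We write $F\phi$ for the function $(x,v)\mapsto F(x,v)\phi(x)$.

## 3. A new limit theorem and its optimality

Let $\xi_i=(u_i,v_i)\in\mathbb R^h\times\mathbb R^q$ and $(U,V)=n^{-1/2}\sum_{i=1}^n\xi_i$. We impose two conditions.

- **(B1)** The $\xi_i$ are independent and centered, and every coordinate satisfies $\mathbb E\exp(|\xi_{ik}|/K)\le2$.
- **(B2)** $\mathrm{Cov}(U)=I_h$ and $\mathrm{Cov}(U,V)=0$.

Nothing is assumed about the dependence among the coordinates of $v_i$, and $u_i$ may be a function of $v_i$. Constants $C,C_0,C_1,\dots$ depend only on $h$ and $K$, and $C$ may change from line to line.

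**Theorem 1.** *Assume (B1) and (B2). Let $\lambda\ge1$ and $L=\lambda+\log q$ satisfy $\lambda L^2\le n$. Put $\varepsilon=(\lambda^3/n)^{1/2}$, and let*

$$\eta\ge C_0(\lambda L^2/n)^{1/4}.$$

*Then, for every Borel function $F:\mathbb R^{h+q}\to[0,1]$,*

$$\mathbb EF(U,V)\le e^{C\varepsilon}\,\mathbb E\int(F\phi)^\eta(x,V)\,dx+Ce^{-\lambda},\tag{3.1}$$

$$\mathbb EF(U,V)\ge e^{-C\varepsilon}\,\mathbb E\int(F\phi)_\eta(x,V)\,dx-Ce^{-\lambda}.\tag{3.2}$$

The error is relative for all probabilities much larger than $e^{-\lambda}$. The vector $V$ keeps its true law and is never approximated by a Gaussian vector. This is why all Borel sets can be handled.

The proof starts from Cramér's exponential tilting. A tilt that moves $U$ by $\theta$ can be realized by replacing about $\|\theta\|\sqrt n$ observations. As in Le Cam's third lemma, the replacements cause almost no drift in $V$. Their fluctuation is of order $n^{-1/4}$, up to logarithms. Integrating over $\theta$ then produces the Gaussian integral.

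**Corollary 1.** *Under (B1) and (B2), if $\log q=o(\sqrt n)$, then the Prokhorov distance in $\|\cdot\|_\infty$ between the laws of $(U,V)$ and $(G,V)$ tends to zero.*

The next theorem shows that this threshold and the radius $\eta$ are both sharp.

**Theorem 2.** *Let $h=1$. There are absolute constants $c,n_0,\lambda_0>0$ such that, for all $n\ge n_0$ and $q\ge n^2$, some vectors $\xi_i$ with entries in $\{0,\pm1\}$ satisfy (B1), (B2) and the following.*

*(i) The distance in Corollary 1 is at least $c\min\{1,(\log^2q/n)^{1/4}\}$.*

*(ii) If $\lambda_0\le\lambda\le\log q$, $\lambda L^2\le n$ and $\eta=c(\lambda L^2/n)^{1/4}$, then some set $\mathcal B$ satisfies*

$$\Pr\{(U,V)\in\mathcal B\}\ge e^{-0.6\lambda},\qquad \mathbb E\int(1_{\mathcal B}\phi)^\eta(x,V)\,dx\le e^{-0.8\lambda}.$$

A first consequence of Theorem 1 is a valid $p$-value after an arbitrary selection event.

**Corollary 2.** *In the setting of Theorem 1, let $\mathcal B$ be any Borel set and define*

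$$\pi(u,v)=\frac{\int_{\|y\|\ge\|u\|-\sqrt h\eta}(1_{\mathcal B}\phi)^{2\eta}(y,v)\,dy}{\int(1_{\mathcal B}\phi)_{2\eta}(y,v)\,dy},$$

*with $\pi=1$ when the denominator vanishes. For $0<\alpha<1$,*

$$\Pr\{\pi(U,V)\le\alpha,\ (U,V)\in\mathcal B\}\le\alpha e^{C\varepsilon}\Pr\{(U,V)\in\mathcal B\}+Ce^{-\lambda}.$$

## 4. False discovery rate control

Return to Section 2, and let $\hat\Gamma_{kj}$ estimate $\Gamma_{kj}$. The same sample may be used for $\hat T$ and $\hat\Gamma$. Take $g(t)=\|t\|$ for $\chi^2$ tests, or $h=1$ and $g(t)=t$ for one-sided tests.

Fix $\alpha\in(0,1/2]$, $\lambda\ge1$ and a tolerance $\delta>0$. Put $b=2\sqrt{h\lambda}$, and let $[z]$ denote $z$ clipped to $[-b,b]$. Define

$$w(t)=([g(t_k)])_{k\le p},\qquad \hat w=w(\hat T),\qquad \hat w^j(x)=w\big((\hat T_k+\hat\Gamma_{kj}(x-\hat T_j))_k\big).$$

Let $w^j(x)$ be the last expression with $T,\Gamma$ in place of $\hat T,\hat\Gamma$.

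A *base rule* has two components, both Borel functions of $w\in\mathbb R^p$. The first is a family of sets $D_c(w)\subseteq\{1,\dots,p\}$ that increases with the rational index $c\in(0,1/2]$. The second is a guess $R(w)$ of the final number of rejections, bounded below by a constant $r_0\ge1$. The rule is otherwise arbitrary. It may, for example, learn weights or clusters from $w$. Write

$$\ell_{j,c}(w)=1\{j\in D_c(w)\}/R(w).$$

The procedure has three steps.

1. For each $j$, compute
$$Q_j(c)=\int_{\|x\|\le b+1}\ell_{j,c}^{\,\delta}(\hat w^j(x))\,\phi^\delta(x)\,dx.$$
2. Put $j$ in the candidate set $\mathcal C$ if $g(\hat T_j)\ge b-1$, or if some $c$ satisfies $j\in D_c(\hat w)$ and $Q_j(c)\le\alpha/p$.
3. Draw an independent uniform variable $\zeta$ on $(0,1)$. Reject $\hat{\mathcal A}=\mathcal C$ if $|\mathcal C|\ge\zeta R(\hat w)$, and reject nothing otherwise.

The scheme of calibrating each hypothesis and then pruning is due to Fithian and Lei (2022). Pruning with a single uniform variable appears in Jin and Candès (2023) and Xu and Ramdas (2023). What we add is the envelope in Step 1 and the proof that it suffices.

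We use the following conditions.

- **(D1)** Every coordinate $\psi$ of every $\psi_{ij}$ satisfies $\mathbb E\exp(|\psi|/K)\le2$.
- **(D2)** $C_1(\lambda L^2/n)^{1/4}\le\delta\le1$, where $L=\lambda+\log(hp)$ and $C_1\ge1$ is a sufficiently large constant.

Let $\mathcal E$ be the event that, for all $j$ and $k$,

$$\|\hat T_j-T_j\|\le\frac{\delta}{16}\max\{1,\|T_j\|/b\},\qquad \|\hat\Gamma_{kj}-\Gamma_{kj}\|\le\frac{\delta}{16b}.$$

Thus the covariance needs to be estimated only entrywise. There is no condition on $\Gamma$, or on the number or size of the signals.

**Theorem 3.** *Assume (D1) and (D2), and let $p_0$ be the number of true nulls. For every base rule,*

$$\mathrm{FDR}\le\alpha\frac{p_0}{p}\exp\big(C\sqrt{\lambda^3/n}\big)+\frac{Cp\,e^{-\lambda}}{r_0}+\Pr(\mathcal E^c).$$

*The same bound holds for the nonrandomized choice $\zeta\equiv1$.*

Provided that $\Pr(\mathcal E)\to1$, we obtain $\limsup\mathrm{FDR}\le\alpha$ with $\delta\to0$ in two ranges:

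- $r_0=1$, $\lambda=\log(np)$ and $\log p=o(n^{1/3})$;
- $r_0\asymp p$, $\lambda\to\infty$ slowly and $\log p=o(n^{1/2})$.

**Remark 1.** The envelope cannot be dropped, and the exponent $1/4$ cannot be improved. Appendix A.3 gives a base rule whose calibrated FDR tends to one when $\delta\le c_\alpha(\log^2p/n)^{1/4}$, even though $T$ and $\Gamma$ are known exactly.

We next study power. Let $\Psi(z)=\Pr\{g(G)\ge z\}$. For any $c>0$, let $D_c(w)$ be the level-$c$ BH set for the $p$-values $\Psi(w_k)$, and let $N_c(w)=|D_c(w)|$. The *BH base rule* uses these sets and $R=N_\gamma\vee r_0$, for a chosen $\gamma>0$. When $\lambda=\log(np)$, clipping does not change BH at levels above $C/n$.

Our benchmark is an oracle that sees $T$ and $\Gamma$ and calibrates as if $T$ were Gaussian. It uses

$$Q_j^*(c,\gamma)=\int_{\|x\|\le b+1}\frac{1\{j\in D_c(w^j(x))\}}{N_\gamma(w^j(x))\vee r_0}\,\phi(x)\,dx$$

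and the cutoff $c_j^*(\alpha,\gamma)=\sup\{c\in(0,1/2]:Q_j^*(c,\gamma)\le\alpha/p\}$, with $\sup\emptyset=0$. Write $H_m=\sum_{k=1}^m1/k$.

**Theorem 4.** *Use the BH base rule with $\delta\le1$, and put $\kappa=C_2\delta b$. On $\mathcal E$, for every $\Gamma$, we have $j\in\mathcal C$ whenever $j\in D_c(\hat w)$ for some*

$$c<e^{-\kappa}c_j^*(\alpha e^{-\kappa},\gamma e^{-\kappa}).\tag{4.1}$$

*If $\gamma=\alpha$, then $D_c(\hat w)\subseteq\mathcal C$ on $\mathcal E$ in each of the following cases.*

*(i) $c<\alpha e^{-2\kappa}/H_p$.*

*(ii) The tests are one-sided, all $\Gamma_{kj}\ge0$, and $c<\alpha e^{-2\kappa}$.*

*(iii) Each $j$ has at most $d$ indices $k$ with $\|\Gamma_{kj}\|>\rho$, where $0<\rho<1$, and for some $\tau\in(0,1)$,*

$$c<(1-\tau)\alpha\exp(-3\kappa-C_2\rho b^2),\qquad N_c(\hat w)\ge d/\tau.$$

By (4.1), non-Gaussianity and unknown covariance cost only factors $e^{-\kappa}$ in the levels, whatever the dependence. Condition (D2) permits $\kappa\to0$ when $\log p=o(n^{1/5})$ in the first range above, and throughout the second. Cases (ii) and (iii) then recover the BH level, and (ii) allows arbitrarily strong correlation.

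Step 3 reports $\mathcal C$ with probability $\min\{1,|\mathcal C|/R(\hat w)\}$. A jump of the BH count near level $\alpha$ could make this probability small. Slightly randomizing the level prevents that.

**Proposition 1.** *Let $r_0=1$, and run the BH base rule with both $\alpha$ and $\gamma$ replaced by $\tilde\alpha=\alpha e^{-y}$, where $y$ is independent and uniform on $[0,\Delta]$. Suppose that, on an event $\mathcal E_1$ determined by the data, $D_{\tilde\alpha e^{-a}}(\hat w)\subseteq\mathcal C$ for every $y$. Then*

$$\mathbb E\,\frac{|D_{\tilde\alpha}(\hat w)\setminus\hat{\mathcal A}|}{N_{\tilde\alpha}(\hat w)\vee1}\le\frac{2aH_p}{\Delta}+\Pr(\mathcal E_1^c).\tag{4.2}$$

**Remark 2.** For BH, one may replace $\ell^{\,\delta}_{j,c}(w)$ by its upper bound $1\{j\in D_c(w+\delta\mathbf 1)\}/R(w-\delta\mathbf 1)$. The proofs are unchanged, and $Q_j(c)$ becomes an $h$-dimensional integral of ordinary BH outputs.

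## 5. Application to model-free inference

Let $(X_i,Y_i)$ be independent copies of $(X,Y)$, where $X\in\mathbb R^p$ is centered with covariance $\Sigma$. Let $\mathcal A$ be the active set, so that $Y$ is independent of $X$ given $X_{\mathcal A}$. A rejection of $j\notin\mathcal A$ is a false discovery.

Following Guo et al. (2022), choose transformations $f=(f_1,\dots,f_h)^\top$ and define

$$B_0=\Sigma^{-1}\mathbb E\{Xf(Y)^\top\},\qquad \nu=f(Y)-B_0^\top X.$$

Let $\beta_j^\top$ be the $j$th row of $B_0$, and let $Z_j$ be $X$ without its $j$th coordinate. Let $e_j$ be the residual from the population least squares regression of that coordinate on $Z_j$, with coefficient vector $\vartheta_j$. Put $\Omega_{kj}=\mathbb E(e_ke_j\nu\nu^\top)$. We assume the following.

- **(M1)** For some matrix $B$ whose rows outside $\mathcal A$ vanish, $Y$ is independent of $X$ given $B^\top X$, and $\mathbb E(X\mid B^\top X)$ is linear in $B^\top X$.
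- **(M2)** The coordinates of $X$ and $\nu$, and the $e_j$, have uniformly bounded sub-Gaussian norms. The smallest eigenvalues of $\Sigma$ and of the $\Omega_{jj}$ are bounded away from zero.
- **(M3)** Each $\vartheta_j$ and each column of $B_0$ has at most $s\ge1$ nonzero entries.

Condition (M1) is the linearity condition of sufficient dimension reduction. The coverage condition of Guo et al. is not needed for FDR control.

Take $\lambda=\log(np)$, $r_0=1$ and $g(t)=\|t\|$. Estimate each $\vartheta_j$ and each column of $B_0$ by the Lasso, with tuning parameter a sufficiently large constant multiple of $\sqrt{\lambda/n}$. With fitted residuals $\hat e_{ij}$ and $\hat\nu_i$, define

$$S_j=\frac1{\sqrt n}\sum_i\hat e_{ij}(\hat\nu_i+\hat\beta_jX_{ij}),\qquad \hat\Omega_{kj}=\frac1n\sum_i\hat e_{ik}\hat e_{ij}\hat\nu_i\hat\nu_i^\top,$$

$$\hat T_j=\hat\Omega_{jj}^{-1/2}S_j,\qquad \hat\Gamma_{kj}=\hat\Omega_{kk}^{-1/2}\hat\Omega_{kj}\hat\Omega_{jj}^{-1/2}.$$

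Then $\|\hat T_j\|^2$ is the statistic of Guo et al., except that the variance estimate uses residuals from the full regression.

**Theorem 5.** *Assume (M1)–(M3). Let $\omega_n=s\lambda/\sqrt n+(s\lambda^3/n)^{1/4}$, and choose $\delta\le1$ with $\omega_n/\delta\to0$.*

*(i) For every base rule, $\limsup\mathrm{FDR}\le\alpha$.*

*(ii) Use the BH base rule with $\gamma=\alpha$, and fix $\alpha_1<\alpha$. If $\delta\sqrt\lambda\to0$ and $N_{\alpha_1}(\hat w)/\lambda^2\to\infty$ in probability, then $\Pr\{D_{\alpha_1}(\hat w)\subseteq\mathcal C\}\to1$.*

*(iii) Use the randomized level of Proposition 1 with fixed $\Delta\in(0,1/2]$. If $\delta\lambda^{3/2}\to0$ and $N_{\alpha/2}(\hat w)/\lambda^5\to\infty$ in probability, then the expected fraction of BH discoveries that are lost, the left side of (4.2), tends to zero.*

When $\log p\asymp\log n$, the requirement $\omega_n\to0$ reduces to $s=o(\sqrt n/\log p)$. This is the sparsity that Guo et al. need for a single test.

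Removing their bound on the number of correlated pairs matters even in their own simulation design. There $X$ is Gaussian with $\Sigma_{jk}=0.5^{|j-k|}$. For adjacent inactive interior predictors, $(e_j,e_{j+1})$ is independent of $\nu$ and has correlation $-0.4$. Hence $\Gamma_{j,j+1}=-0.4I_h$ for a number of pairs of order $p$.

## 6. Conclusions and discussions

We have shown that uncorrelated normalized sums decouple over all Borel sets, with the optimal enlargement and up to the sharp dimension threshold. Conditional methods designed for exactly Gaussian statistics can therefore be used with non-Gaussian data in ultrahigh dimension. In particular, FDR control for debiased and model-free tests needs no weak dependence assumption.

Some limits remain. Under general dependence, our power guarantee is relative to the Gaussian oracle, which may reject less than BH. The constants in (D2) are not optimized, and we have not studied the choice of $\delta$ numerically. The sharpness results concern arbitrary rules, so a particular rule may tolerate a smaller $\delta$.

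## Appendix

### A.1 Proof of Theorem 1

Put $b=2\sqrt{h\lambda}$. For $\|\theta\|\le b$ let $a=\theta/\sqrt n$. Since $\lambda^3\le n$, we have $\|a\|\le2\sqrt h\,n^{-1/3}$. If $n$ is below a constant depending on $h$ and $K$, then $\lambda$ is bounded, and both the theorem and (A.3) below are trivial for large $C$. We may therefore assume that $\|a\|$ is sufficiently small.

*Step 1: tilting.* Let $P_i$ be the law of $\xi_i$, and let $r_i=e^{a^\top u_i}/\mathbb Ee^{a^\top u_i}$. Taylor expansion and (B1) give

$$\log\mathbb Ee^{a^\top u_i}=\tfrac12\mathbb E(a^\top u_i)^2+O(\|a\|^3),\qquad \|r_i-1-a^\top u_i\|_{L^2}\le C\|a\|^2.\tag{A.1}$$

Summing over $i$ and using (B2),

$$\mathbb Ee^{\theta^\top U}=\exp\{\|\theta\|^2/2+O(\varepsilon)\}.\tag{A.2}$$

Apply Chernoff's bound to each coordinate with parameter $\pm\sqrt\lambda$. Since $\varepsilon\le1$, this gives

$$\Pr(\|U+G\|>b)+\Pr(\|U\|\ge b-2)\le Ce^{-\lambda}.\tag{A.3}$$

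*Step 2: a tilt is nearly a translation.* Independently over $i$, couple $\xi_i\sim P_i$ maximally with $\xi_i'\sim r_i\,dP_i$. On the event $\{\xi_i\ne\xi_i'\}$, the two vectors have subprobability laws $(1-r_i)_+dP_i$ and $(r_i-1)_+dP_i$.

By (B1), $\mathbb E|\xi_{ik}|^m\le2m!K^m$, and by (A.1), $\|r_i-1\|_{L^2}\le C\|a\|$. The Cauchy–Schwarz inequality therefore gives, for $m\ge2$,

$$\mathbb E|\xi_{ik}'-\xi_{ik}|^m\le2^{m-1}\mathbb E\big(|\xi_{ik}|^m|r_i-1|\big)\le C\|a\|\,m!\,(4K)^m.$$

Let $(U',V')=n^{-1/2}\sum_i\xi_i'$. Apply Bernstein's inequality in moment form (Boucheron et al., 2013, Theorem 2.10). Each coordinate of $(U',V')-(U,V)$ is within

$$C\big(\sqrt{\|a\|L}+L/\sqrt n\big)\le C(\lambda L^2/n)^{1/4}$$

of its mean, except with probability $2e^{-2L}$. By (A.1) and (B2), the mean vector is

$$n^{-1/2}\sum_i\mathbb E(\xi_ir_i)=n^{-1}\sum_i\mathbb E(\xi_iu_i^\top)\theta+O(\lambda/\sqrt n)=(\theta,0)+O(\lambda/\sqrt n),$$

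where the remainder is uniform over coordinates and $\lambda/\sqrt n\le(\lambda L^2/n)^{1/4}$. A union bound gives, for large $C_0$,

$$\Pr\{\|(U',V')-(U+\theta,V)\|_\infty\ge\eta\}\le2(h+q)e^{-2L}\le Ce^{-2\lambda}.\tag{A.4}$$

*Step 3: integrating over the tilt.* We have $\phi(U-\theta)=\phi(U)e^{\theta^\top U-\|\theta\|^2/2}$. Hence, for $\|\theta\|\le b$, (A.2) yields

$$I(\theta):=\mathbb E\{F(U,V)\phi(U-\theta)\}=e^{O(\varepsilon)}\,\mathbb E(F\phi)(U',V').$$

Since $0\le F\phi\le1$, (A.4) implies

$$\mathbb E(F\phi)_\eta(U+\theta,V)-Ce^{-2\lambda}\le\mathbb E(F\phi)(U',V')\le\mathbb E(F\phi)^\eta(U+\theta,V)+Ce^{-2\lambda}.$$

Because $\phi$ integrates to one, $\mathbb EF(U,V)=\int I(\theta)\,d\theta$. The region $\|\theta\|>b$ contributes between $0$ and $\Pr(\|U+G\|>b)\le Ce^{-\lambda}$. The ball $\|\theta\|\le b$ has volume $C\lambda^{h/2}\le Ce^\lambda$.

Integrating the upper bound over the ball, and then extending the integral to $\mathbb R^h$, gives

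$$\mathbb EF(U,V)\le e^{C\varepsilon}\,\mathbb E\int(F\phi)^\eta(U+\theta,V)\,d\theta+Ce^{-\lambda}.$$

The substitution $x=U+\theta$ proves (3.1). The same argument proves (3.2). In that case, extending the integral adds at most $\int_{\|\theta\|>b}\mathbb E\phi(U+\theta)\,d\theta$, which is at most $Ce^{-\lambda}$ by (A.3). ∎

### A.2 Proofs of Corollaries 1 and 2

For Corollary 1, let $\lambda\to\infty$ so slowly that $\eta=C_0(\lambda L^2/n)^{1/4}\to0$. Then $\varepsilon\to0$. For every Borel set $\mathcal B$, we have $(1_{\mathcal B}\phi)^\eta\le1_{\mathcal B^\eta}\phi^\eta$ and $\int(\phi^\eta-\phi)\le C\eta$. Thus (3.1) gives

$$\Pr\{(U,V)\in\mathcal B\}\le\Pr\{(G,V)\in\mathcal B^\eta\}+o(1),$$

uniformly in $\mathcal B$. This is the claim.

For Corollary 2, take $F=1_{\mathcal B}1\{\pi\le\alpha\}$ and put

$$M(t,v)=\int_{\|y\|\ge t}(1_{\mathcal B}\phi)^\eta(y,v)\,dy,\qquad m(v)=\int(1_{\mathcal B}\phi)_\eta(y,v)\,dy.$$

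If $(F\phi)^\eta(x,v)>0$, then $\pi(x',v')\le\alpha$ at some point within $\eta$ of $(x,v)$. By (2.3), this forces $M(\|x\|,v)\le\alpha m(v)$. Since $M(\cdot,v)$ is the tail function of a finite measure,

$$\int(F\phi)^\eta(x,v)\,dx\le\int(1_{\mathcal B}\phi)^\eta(x,v)\,1\{M(\|x\|,v)\le\alpha m(v)\}\,dx\le\alpha m(v).$$

Now apply (3.1) to $F$ and (3.2) to $1_{\mathcal B}$. ∎

### A.3 Proofs of Theorem 2 and Remark 1

*The construction.* Let $J=\lfloor\log q/(4\log24)\rfloor$, which is at least one for large $n$. We first find $a_1,\dots,a_n\in\{\pm1\}^q$ such that every $z\in\{0,\pm1,\pm2\}^n$ with $k\ge J$ nonzero entries satisfies

$$\Big\|\sum_iz_ia_i\Big\|_\infty\ge\sqrt{kJ}/2.\tag{A.5}$$

Choose all entries of the $a_i$ as independent random signs. Split the support of $z$ into $J$ groups of size at least $k/(2J)$. In a fixed coordinate, each group sum is symmetric, has variance at least $k/(2J)$, and has kurtosis at most 3. By the Paley–Zygmund inequality, it is at least $\sqrt{k/(4J)}$ with probability at least $1/24$.

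So each coordinate attains (A.5) with probability at least $24^{-J}\ge q^{-1/4}$, independently of the other coordinates. The probability that (A.5) fails for some $z$ is at most $5^n\exp(-q^{3/4})<1$. Suitable $a_i$ therefore exist, and we fix them.

Let $\sigma_i,\sigma_i'$ be independent random signs. Put $y_i=\sigma_i'(1+\sigma_i)/2$, $u_i=\sigma_i=2|y_i|-1$ and $v_i=y_ia_i$. Conditions (B1) and (B2) hold. Let $\mathcal S$ be the finite support of $(U,V)$.

Suppose that $(u',v')\in\mathcal S$ and $\|v'-V\|_\infty<\eta$. By (A.5), the underlying sequences $y'$ and $y$ differ in at most $J+4n\eta^2/J$ places. Each such place changes $U$ by at most $2/\sqrt n$. Therefore

$$(x,V)\in\mathcal S^\eta\ \Longrightarrow\ |x-U|\le r:=\eta+C\Big(\frac{\log q}{\sqrt n}+\frac{\sqrt n\,\eta^2}{\log q}\Big).\tag{A.6}$$

*Part (i).* Suppose that $\log q\le c_1\sqrt n$, and take $\eta=c_1(\log^2q/n)^{1/4}$. For small $c_1$ we have $\eta\le r\le1/4$. By (A.6), $\Pr\{(G,V)\in\mathcal S^\eta\}\le1/4$, whereas $\Pr\{(U,V)\in\mathcal S\}=1$. So the distance is at least $\eta$. For larger $q$, use the construction with $\lfloor e^{c_1\sqrt n}\rfloor$ coordinates and set the others to zero.

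*Part (ii).* For large $\lambda_0$, the assumptions imply $\log q\le c_1\sqrt n$. Also $L\le2\log q$, so $r\le C+Cc^2\sqrt\lambda\le0.05\sqrt\lambda$ for small $c$ and large $\lambda_0$.

Let $\mathcal B=\mathcal S\cap\{u\ge\sqrt\lambda\}$. If $(x,V)\in\mathcal B^\eta$, then $x\ge\sqrt\lambda-\eta$ and $U\ge0.9\sqrt\lambda$. By Hoeffding's inequality,

$$\mathbb E\int(1_{\mathcal B}\phi)^\eta(x,V)\,dx\le\Pr(U\ge0.9\sqrt\lambda)\Pr(G\ge0.9\sqrt\lambda)\le e^{-0.81\lambda}.$$

On the other hand, apply (3.2) with $q=1$ and $V=0$. For large $\lambda_0$ it gives

$$\Pr(U\ge\sqrt\lambda)\ge e^{-C}\Pr(G\ge\sqrt\lambda+C)-Ce^{-\lambda}\ge e^{-0.6\lambda}.$$

*Remark 1.* Let $q\ge n^2$, $\log q=o(\sqrt n)$, $p=2q$ and $\lambda=\log(np)$. Use one-sided tests with $T=(U,\dots,U,\sqrt2V)$, where $U$ is repeated $q$ times. All hypotheses are null. Let $R\equiv q$. Let $D_c(w)=\{1,\dots,q\}$ if $w$ is in the support of $T$, and $D_c(w)=\emptyset$ otherwise.

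Every $T_k$ satisfies $\mathbb Ee^{tT_k}\le e^{t^2/2}$, so $\|T\|_\infty\le b-1$ with probability tending to one. If $\delta\le c_\alpha(\log^2p/n)^{1/4}$ with $c_\alpha$ small, then (A.6) with $\eta=\delta$ eventually has $r\le\alpha/2$. On that event, $Q_j(c)\le r/q\le\alpha/p$ for all $j\le q$. These $q$ hypotheses are then rejected, so $\mathrm{FDR}\to1$. ∎

### A.4 Proof of Theorem 3

Write $\eta=\delta/16$, and note that $b\ge2$. We first show that, on $\mathcal E$,

$$\|\hat w-w(T)\|_\infty\le2\eta,\qquad \|\hat w^j(x)-w^j(x)\|_\infty\le9\eta,\tag{A.7}$$

where the second bound is claimed for $\|T_j\|\le b$ and $\|x\|\le b+1$.

The first bound is immediate in coordinates with $\|T_k\|\le2b$. In the other coordinates, both statistics are clipped to the same value. For the second bound, the unclipped vectors in coordinate $k$ differ by

$$(\hat T_k-T_k)+(\hat\Gamma_{kj}-\Gamma_{kj})(x-\hat T_j)+\Gamma_{kj}(T_j-\hat T_j).$$

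The last two terms have total norm at most $4\eta$. If $\|T_k\|\le5b$, the first has norm at most $5\eta$. If $\|T_k\|>5b$, both vectors lie within $\eta\|T_k\|/b+4\eta+2b+1\le\|T_k\|-b$ of $T_k$, so they are clipped to the same value. This proves (A.7).

Let $\mathcal H_0$ be the set of true nulls. Given the data, Step 3 has expected false discovery proportion at most $|\mathcal C\cap\mathcal H_0|/R(\hat w)$, for either choice of $\zeta$. Hence

$$\mathrm{FDR}\le\Pr(\mathcal E^c)+\sum_{j\in\mathcal H_0}\mathbb E\Big[1_{\mathcal E}\frac{1\{j\in\mathcal C\}}{R(\hat w)}\Big].\tag{A.8}$$

Fix $j\in\mathcal H_0$ and define $(U,V)$ by (2.1). Conditions (B1) and (B2) hold with $q=hp$ and with $(1+h)K$ in place of $K$. Put

$$W(x,v)=w\big((\mu_k+v_k+\Gamma_{kj}x)_k\big),\qquad A_m(c,v)=\int_{\|x\|\le b+1}\ell_{j,c}^{\,m\eta}(W(x,v))\,\phi^\delta(x)\,dx.$$

Then $w(T)=W(U,V)$ and $w^j(x)=W(x,V)$. Define the Borel function

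$$F(u,v)=1\{\|u\|\le b\}\,\sup\big\{\ell_{j,c}^{\,3\eta}(W(u,v)):A_7(c,v)\le\alpha/p\big\},$$

where the supremum is over rational $c\in(0,1/2]$. It takes values in $[0,1/r_0]$.

Work on $\mathcal E\cap\{\|U\|<b-2\}$. Here $g(\hat T_j)<b-1$. By (A.7) and (2.3), we have $A_7(c,V)\le Q_j(c)$ and $\ell_{j,c}(\hat w)\le\ell_{j,c}^{\,3\eta}(W(U,V))$. Therefore, on this event,

$$1\{j\in\mathcal C\}/R(\hat w)\le F(U,V).\tag{A.9}$$

Moving $(x,v)$ by less than $\eta/\sqrt h$ in $\|\cdot\|_\infty$ moves $W$ by less than $2\eta$. Applying (2.3) both to the integrand of $A_m$ and to the function inside the supremum gives

$$(F\phi)^{\eta/\sqrt h}(x,v)\le1\{\|x\|\le b+1\}\,\phi^\delta(x)\sup\big\{\ell_{j,c}^{\,5\eta}(W(x,v)):A_5(c,v)\le\alpha/p\big\}.$$

The set of admissible $c$ does not depend on $x$, and the functions increase with $c$. By monotone convergence, the right side has integral at most $\alpha/p$ in $x$, for every $v$.

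By (D2), Theorem 1 applies to $r_0F$ with radius $\eta/\sqrt h$. It gives

$$\mathbb EF(U,V)\le e^{C\varepsilon}\alpha/p+Ce^{-\lambda}/r_0.$$

By (A.3), the event $\|U\|\ge b-2$ adds at most $Ce^{-\lambda}/r_0$ to the $j$th term of (A.8). Combining this with (A.9) and summing over $j$ completes the proof. ∎

### A.5 Proofs of Theorem 4 and Proposition 1

The hazard rate of $g(G)$ is at most $C(1+z_+)$ at $z$, so $\log\Psi$ is $Cb$-Lipschitz on $(-\infty,b+2]$. Take $C_2$ large. Then $\phi^\delta\le e^\kappa\phi$ on $\|x\|\le b+1$. Moreover, if $w\in[-b,b]^p$ and $\|w'-w\|_\infty\le2\delta$, corresponding $p$-values differ by a factor of at most $e^\kappa$, so

$$D_{ce^{-\kappa}}(w)\subseteq D_c(w')\subseteq D_{ce^\kappa}(w).$$

Let $j\in D_c(\hat w)$ with $c\le1/2$. We may assume that $g(\hat T_j)<b-1$, since otherwise $j\in\mathcal C$. As $g(\hat T_j)\ge0$, we have $\|\hat T_j\|<b-1$, and so $\|T_j\|\le b$ on $\mathcal E$. Now (A.7) gives

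$$Q_j(c')\le e^\kappa Q_j^*(c'e^\kappa,\gamma e^{-\kappa})\quad\text{for all }c'.$$

Choosing a rational $c'$ between the two sides of (4.1) proves the first assertion.

For (i)–(iii), write $\alpha'=\alpha e^{-\kappa}$, $c^*=c_j^*(\alpha',\alpha')$ and $P(x)=\Psi([g(x)])$. Note that $P(x)$ is the $j$th $p$-value of $w^j(x)$, and that $\Pr\{P(G)\le t\}\le t$ for $t\le1/2$. It suffices to bound $c^*$ from below. The first two arguments adapt those of Benjamini and Yekutieli (2001) and Fithian and Lei (2022).

*(i)* If $c_1\le\alpha'$ and $j\in D_{c_1}(w^j(x))$, then $P(x)\le c_1$ and $N_{\alpha'}(w^j(x))\ge\lceil pP(x)/c_1\rceil$. Integrating gives $Q_j^*(c_1,\alpha')\le c_1H_p/p$. Hence $c^*\ge\alpha'/H_p$.

*(ii)* The count $N(x)=N_{\alpha'}(w^j(x))$ is nondecreasing in $x$, and $P(x)$ is nonincreasing. If the set $\{x:j\in D_{\alpha'}(w^j(x))\}$ is nonempty, let $m$ be the minimum of $N$ on it, attained at $x_1$.

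Points of this set with $x\le x_1$ have $N(x)=m$, and those with $x>x_1$ have $P(x)\le P(x_1)$. In both cases $P(x)\le\alpha'm/p$. Thus $Q_j^*(\alpha',\alpha')\le\alpha'/p$, and $c^*\ge\alpha'$.

*(iii)* Put $\kappa'=\kappa+C_2\rho b^2$ and $c_1=(1-\tau)\alpha'e^{-\kappa'}$. Consider $\hat w$ together with all the vectors $w^j(x)$ for $\|x\|\le b+1$. Outside a fixed set of at most $d$ coordinates, any two of these vectors differ by at most $3\rho b+\delta$. Their $p$-values in those coordinates differ by a factor of at most $e^{\kappa'}$.

Let $m$ be the maximum of $N_{c_1}$ over these vectors, so that $m\ge N_c(\hat w)\ge d/\tau$. Every $w^j(x)$ then has at least $m-d$ $p$-values not exceeding $e^{\kappa'}c_1m/p\le\alpha'(m-d)/p$. Hence $N_{\alpha'}(w^j(x))\ge m-d\ge(1-\tau)m$.

Also, $j\in D_{c_1}(w^j(x))$ implies $P(x)\le c_1m/p$. It follows that

$$Q_j^*(c_1,\alpha')\le\frac{c_1}{(1-\tau)p}\le\frac{\alpha'}p,$$

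and $c^*\ge c_1$. This proves Theorem 4.

For Proposition 1, let $N(y)=N_{\alpha e^{-y}}(\hat w)$, and suppose that $\mathcal E_1$ holds and $N(y)\ge1$. Both the fraction of BH discoveries outside $\mathcal C$ and the probability that $\mathcal C$ is not reported are at most

$$1-N(y+a)/N(y)\le H_{N(y)}-H_{N(y+a)}.$$

The function $y\mapsto H_{N(y)}$ is nonincreasing with values in $[0,H_p]$. So the right side integrates to at most $aH_p$ over $[0,\Delta]$, which gives (4.2). ∎

### A.6 Proof of Theorem 5

Constants may now depend on those in (M2) and on the Lasso tuning constant. Write $\lesssim$ for an inequality up to such a constant, uniform in $j$ and $k$.

By (M1), $\mathbb E(X\mid Y,B^\top X)=\Sigma B(B^\top\Sigma B)^-B^\top X$. So the columns of $B_0$ lie in the span of $B$, and $\beta_j=0$ for $j\notin\mathcal A$. Put $\sigma_j^2=\mathbb Ee_j^2$, which is bounded above and away from zero, and define

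$$\psi_{ij}=\Omega_{jj}^{-1/2}e_{ij}\nu_i,\qquad \mu_j=\sqrt n\,\sigma_j^2\Omega_{jj}^{-1/2}\beta_j.$$

The $\psi_{ij}$ are centered because $\mathbb E(X\nu^\top)=0$. Condition (D1) follows from (M2), and (D2) holds for large $n$. By Theorem 3, part (i) follows once we show that $\Pr(\mathcal E)\to1$.

*Basic bounds.* All bounds below hold simultaneously with probability tending to one. Bernstein's inequality and a union bound show that all entries of

$$n^{-1}\sum_iX_iX_i^\top,\qquad n^{-1}\sum_iX_ie_{ij},\qquad n^{-1}\sum_iX_i\nu_i^\top,\qquad n^{-1}\sum_ie_{ij}\nu_i$$

are within $C\sqrt{\lambda/n}$ of their means. In addition, $|X_{ij}|+|e_{ij}|+\|\nu_i\|\lesssim\sqrt\lambda$ for all $i$.

Since $s\sqrt{\lambda/n}\to0$, the sample Gram matrix is uniformly positive definite on the cone $\|z\|_1\le4\sqrt s\|z\|$. The standard Lasso bound (Bühlmann and van de Geer, 2011, Theorem 6.1) therefore applies to every regression. It gives $\ell_1$ error $\lesssim s\sqrt{\lambda/n}$ and mean squared in-sample prediction error $\lesssim s\lambda/n$. The optimality conditions give $\|n^{-1}\sum_iZ_{ij}\hat e_{ij}\|_\infty\lesssim\sqrt{\lambda/n}$.

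*The scores.* With a subscript $-j$ denoting deletion of row $j$,

$$S_j-\Omega_{jj}^{1/2}T_j=\frac1{\sqrt n}\sum_i(\hat e_{ij}-e_{ij})\nu_i+(B_0-\hat B_0)_{-j}^\top\frac1{\sqrt n}\sum_iZ_{ij}\hat e_{ij}+\sqrt n\,\beta_j\Big(\frac1n\sum_i\hat e_{ij}X_{ij}-\sigma_j^2\Big).$$

By Hölder's inequality, the first two terms are $\lesssim s\lambda/\sqrt n$. By the Cauchy–Schwarz inequality, the last parenthesis is $\lesssim\sqrt{s\lambda/n}$. Moreover, $\sqrt n\|\beta_j\|\lesssim\|\mu_j\|\lesssim\|T_j\|+\sqrt\lambda$.

*The covariances.* We use the following consequence of Kuchibhotla and Chakrabortty (2022, Theorem 3.1). If $W_i$ are independent with $\mathbb E\exp(|W_i/K|^{1/2})\le2$, then

$$\Pr\Big\{\Big|n^{-1}\sum_i(W_i-\mathbb EW_i)\Big|>C\big(\sqrt{t/n}+t^2/n\big)\Big\}\le2e^{-t}.$$

With $t=3\lambda$, this shows that $n^{-1}\sum_ie_{ik}e_{ij}\nu_i\nu_i^\top$ is within $C\lambda/\sqrt n$ of $\Omega_{kj}$.

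Next, write $\hat e_{ij}\hat\nu_i-e_{ij}\nu_i=(\hat e_{ij}-e_{ij})\hat\nu_i+e_{ij}(\hat\nu_i-\nu_i)$. The $\ell_1$ bound gives $\max_i\|\hat\nu_i\|\lesssim\sqrt\lambda$, so

$$n^{-1}\sum_i\|\hat e_{ij}\hat\nu_i-e_{ij}\nu_i\|^2\lesssim s\lambda^2/n.$$

The Cauchy–Schwarz inequality now gives $\|\hat\Omega_{kj}-\Omega_{kj}\|\lesssim\lambda\sqrt{s/n}\lesssim\omega_n/b$. The inverse square root is Lipschitz on matrices with eigenvalues bounded away from zero. Combining these bounds,

$$\|\hat\Gamma_{kj}-\Gamma_{kj}\|\lesssim\omega_n/b,\qquad \|\hat T_j-T_j\|\lesssim\omega_n\max\{1,\|T_j\|/b\}.$$

Since $\omega_n/\delta\to0$, we obtain $\Pr(\mathcal E)\to1$. This proves (i).

*Power.* The vector $e=(e_j)_j$ equals $\mathrm{diag}(\sigma_j^2)\Sigma^{-1}X$, so $\|\mathrm{Cov}(e)\|\le C$. For any square-integrable $W$, we have $\sum_k(\mathbb Ee_kW)^2\le\|\mathrm{Cov}(e)\|\,\mathbb EW^2$. Taking $W$ to be each entry of $e_j\nu\nu^\top$ gives $\sum_k\|\Gamma_{kj}\|^2\le C$. Thus Theorem 4(iii) applies with $d=\lceil C/\rho^2\rceil$, for every $\rho$.

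For (ii), take $\tau$ and $\rho\lambda$ to be sufficiently small constants. Then $d/\tau=O(\lambda^2)$ and $\kappa\to0$, so Theorem 4(iii) applies with $c=\alpha_1$ with probability tending to one.

For (iii), choose $x_n\to0$ so slowly that $x_n^3N_{\alpha/2}(\hat w)/\lambda^5\to\infty$ in probability. Take

$$\tau=x_n/\lambda,\qquad \rho=x_n/\lambda^2,\qquad a=2\tau+3\kappa+C_2\rho b^2.$$

Then $d/\tau=O(\lambda^5/x_n^3)$, and $\tilde\alpha e^{-a}\ge\alpha/2$ for large $n$. By Theorem 4(iii), the hypothesis of Proposition 1 holds on an event of probability tending to one. Finally, $aH_p\lesssim x_n+\delta\lambda^{3/2}\to0$. ∎
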